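\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\on{\operatorname}
\newcommand\Sym{\on{Sym}}
\newcommand\Var{\on{Var}}
\newcommand\Free{\on{Free}}
\newcommand\mcl{\mathcal}
\newcommand\LL{\mathbb{L}}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\sq{/\!\!/}

\begin{document}

\title{Quadrics With Irrational Zeta Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the motivic zeta function of a smooth quadric need not be rational, even after inverting the class of the affine line. In characteristic zero, rationality fails for the generic quadric in at least $12$ variables, for every variety of isotropic flags of the generic form in at least $16$ variables, and for a product of four conics. All of these varieties are cellular over the algebraic closure. The proof rests on a general obstruction to rationality for twisted forms, expressed in terms of equivariant Morava $K$-theory.
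\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic zero. We write $K_0(\Var_k)$ for the ring generated by classes $[X]$ of $k$-varieties, with relations $[X]=[Y]+[X\setminus Y]$ for $Y\subset X$ closed and $[X][Y]=[X\times Y]$. Set $\LL=[\mathbb{A}^1]$.

\begin{defn}[{\cite{kapranov}}]
The motivic zeta function of a quasi-projective $k$-variety $X$ is
$$Z_X(t)=\sum_{m\geq 0}[\Sym^m X]\,t^m.$$
A power series over a ring $R$ is \emph{rational} if its product with some element of $1+tR[t]$ is a polynomial.
\end{defn}

The coefficients of a rational series lie in a finitely generated subring of $R$, namely the one generated by the coefficients of a numerator and a denominator.

\begin{exam}
One has $Z_X=Z_Y\cdot Z_{X\setminus Y}$ and $Z_{X\times\mathbb{A}^1}(t)=Z_X(\LL t)$ \cite[\S3]{LL04}. So a variety paved by affine spaces has rational zeta function. Over an algebraically closed field, this applies to every smooth quadric and every flag variety.
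\end{exam}

What happens when the field is not closed? For curves, Kapranov proved rationality in the presence of a rational point, and Litt removed this hypothesis.

\begin{prop}[{\cite{litt}}]
Every smooth, projective, geometrically connected curve has rational motivic zeta function.
\end{prop}

\begin{exam}\label{conic}
The symmetric powers of a conic $C$ are Severi--Brauer varieties. Litt's formula for their classes gives
$$Z_C(t)=\frac{1+[C]t+\LL t^2}{(1-t^2)(1-\LL^2t^2)}.$$
\end{exam}

One might hope that twisting a flag variety only changes the shape of the rational function, as it does here. The purpose of this paper is to show that twisting can destroy rationality altogether.

\begin{rem}
There is some evidence on the hopeful side. Shein proves rationality for Severi--Brauer varieties of index $2$ \cite{shein1}, and Porzio proves rationality modulo $\LL$ for geometrically rational surfaces \cite{porzio}. On the other side, Larsen and Lunts show that complex surfaces of non-negative Kodaira dimension have irrational zeta function \cite{LL04}. They also find a K3 surface over $\QQ$ for which irrationality survives the inversion of $\LL$ \cite{LL20}. Shein extends the first of these results to higher dimensions \cite{shein2}, and Ershov uses unramified cohomology to give unirational and Fano examples over $\CC$ \cite{ershov}. In each of these examples, $Z_X(t)$ is already irrational over the algebraic closure.
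\end{rem}

No invariant of $X_{\bar k}$ can detect irrationality for a quadric $X$. Neither can Chow motives with rational coefficients, since the motive of a quadric is a sum of twists of Artin motives. We will instead specialize the base field so that $Z_X(t)$ turns into a product of zeta functions of finite quotients. The obstruction then comes from torsion in the cohomology of these quotients.

Let $G=\mu_{e_1}\times\cdots\times\mu_{e_d}$ act on a quasi-projective complex variety $X$. Its \emph{twisted form} is the variety
$$X^\tau=\big(X\times\on{Spec}k_d(s_1^{1/e_1},\dots,s_d^{1/e_d})\big)/G$$
over the field $k_d=\CC((s_1))\cdots((s_d))$. We write $X/G$ for the quotient variety, $X\sq G$ for the quotient stack, and $K(n)$ for Morava $K$-theory of height $n$ at a prime $p$. The cohomology of a stack means that of its homotopy type, which for $X\sq G$ is the Borel construction.

\begin{defn}
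A smooth projective complex $G$-variety $X$ is \emph{even} if $K(n)^*(X^H\sq(G/H))$ vanishes in odd degrees for all subgroups $H\subset G$, all primes $p$, and all $n\geq1$.
\end{defn}

Our general result is the following.

\begin{thm}\label{criterion}
Let $X$ be a smooth projective complex $G$-variety such that $H^{\rm odd}(X^H,\QQ)=0$ for all $H\subset G$. If the classes $[\Sym^mX^\tau]$, $m\geq0$, lie in a finitely generated subring of $K_0(\Var_{k_d})[\LL^{-1}]$, then $X$ is even.
\end{thm}

We apply it to the diagonal quadratic forms
\begin{align*}
q_1&=\langle1,s_1,s_2\rangle,& q_2&=\langle1,s_3,s_4\rangle,\\
q_3&=\langle1,s_1s_3,s_2s_4\rangle,& q_4&=\langle1,s_1s_4,s_2s_3s_4\rangle
\end{align*}
to obtain the main theorem.

\begin{thm}\label{main}
Let $F$ be any field of characteristic zero, and let $X/k$ be one of the following.
\begin{enumerate}
\item The product of the four conics $q_j=0$, over $k=F(s_1,\dots,s_4)$.
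\item The quadric in $\PP^{11}$ defined by $s_5q_1\perp s_6q_2\perp s_7q_3\perp s_8q_4$, over $k=F(s_1,\dots,s_8)$.
\item The quadric $a_1x_1^2+\cdots+a_Nx_N^2=0$, over $k=F(a_1,\dots,a_N)$, where $N\geq12$.
\item The variety of isotropic flags of any given dimensions $1\leq m_1<\cdots<m_l\leq N/2$ for the form in (3), where $N\geq16$.
\end{enumerate}
Then no finitely generated subring of $K_0(\Var_k)[\LL^{-1}]$ contains all the classes $[\Sym^mX]$. In particular, $Z_X(t)$ is rational neither over $K_0(\Var_k)$ nor over $K_0(\Var_k)[\LL^{-1}]$.
\end{thm}

\begin{rem}
A rational point does not help. Adding a hyperbolic plane to the form in (2) gives a $k$-rational quadric of class $1+\LL[X]+\LL^{12}$. Its zeta function is again irrational.
\end{rem}

\begin{rem}
Several ideas in the proof have precedents. Torsion in cohomology was used as a motivic measure by Ekedahl \cite{ekedahl}. Proposition \ref{product} is modeled on the Galkin--Shinder formula for categorical zeta functions, proved in \cite{BGLL} and \cite{gyenge}, and on Tamanoi's formulas for orbifold Euler characteristics \cite{tamanoi}. Lemma \ref{hopf} is in the spirit of Browder's work on torsion in $H$-spaces \cite{browder}. The Brauer classes in Proposition \ref{fourconics} are produced by the method of Saltman \cite{saltman} and Bogomolov \cite{bogomolov}.
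\end{rem}

\section{Twisted Forms and the Serre Invariant}

We first move the problem to $\CC$. Here and below we use that, for a finite group $\Gamma$, the class of any quasi-projective $\Gamma$-variety is an integral combination of classes of smooth projective $\Gamma$-varieties. This follows from equivariant compactification and resolution.

\begin{prop}\label{serre}
There is a ring homomorphism
$$\sigma:K_0(\Var_{k_d})[\LL^{-1}]\to K_0(\Var_\CC)/(\LL-1)$$
such that $\sigma[X^\tau]=[X^G]$ for every quasi-projective complex $G$-variety $X$.
\end{prop}

\begin{proof}
Let $F$ be an extension of $\CC$. By \cite[Theorem 5.4]{nicaise}, the motivic Serre invariant is a ring homomorphism
$$K_0(\Var_{F((s))})\to K_0(\Var_F)/(\LL-1).$$
It sends a smooth proper variety to the class of the special fiber of any weak N\'eron model. We claim that it sends the twist of an $F$-variety $Y$ with $\mu_e$-action to $[Y^{\mu_e}]$. This is essentially due to Edixhoven \cite{edixhoven} and Hartmann \cite{hartmann}, and we recall the argument.

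By additivity we may take $Y$ smooth and projective. Put $\mcl O=F[[s]]$ and $\mcl O'=F[[s^{1/e}]]$. The $\mu_e$-fixed scheme of the Weil restriction $\on{Res}_{\mcl O'/\mcl O}(Y_{\mcl O'})$ is smooth over $\mcl O$, and its generic fiber is the twist of $Y$. As $Y$ is proper, all unramified points of the generic fiber extend, so this is a weak N\'eron model. Its special fiber is the fixed locus in the scheme of $(e-1)$-jets of $Y$. Truncation of jets exhibits it as a tower of torsors under vector bundles over $Y^{\mu_e}$, which proves the claim.

In particular $\LL\mapsto1$, so we may compose these homomorphisms for $s_d,\dots,s_1$ in turn. The factors of $G$ commute, so the claim applies at each step.
\end{proof}

Let $X^{(H)}\subset X$ be the locus of points with stabilizer exactly $H$. Set
\begin{equation}\label{zeta}
U_H=X^{(H)}/G,\qquad \zeta(t)=\prod_{H\subset G}Z_{U_H}(t^{[G:H]})\in K_0(\Var_\CC)[[t]].
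\end{equation}

\begin{cor}\label{specialize}
We have $\sigma(Z_{X^\tau}(t))\equiv\zeta(t)$ modulo $\LL-1$.
\end{cor}

\begin{proof}
We have $\Sym^m(X^\tau)=(\Sym^mX)^\tau$. A $G$-invariant effective $0$-cycle on $X$ is uniquely a sum of orbits, and the orbits with stabilizer $H$ are parametrized by $U_H$. Finally, varieties related by a geometrically bijective morphism have the same class in characteristic zero.
\end{proof}

\begin{exam}
Let the Klein four-group act faithfully on $\PP^1$. Then $U_1$ is $\PP^1$ minus three points, and $U_H$ is a point for each of the three subgroups of order $2$. So $\zeta(t)\equiv(1-t^4)/(1-t^2)^3$. This agrees with Example \ref{conic}, since $\sigma[C]=0$.
\end{exam}

\section{Measures From Morava $E$-Theory}

Fix a prime $p$ and an integer $n\geq1$. Let $E$ be the Morava $E$-theory of the height $n$ Honda formal group over $\kappa=\FF_{p^n}$. It is an even, $2$-periodic $\mathbb{E}_\infty$-ring, and $v_0=p,v_1,\dots,v_{n-1}$ is a regular sequence in $\pi_*E$ with quotient $\kappa[u^{\pm1}]$. Tensor products of $E$-modules are taken over $E$. We use the periodicity to regard homotopy groups as $\ZZ/2$-graded. Put
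$$v=v_{n-1},\qquad A=E/v_0\otimes\cdots\otimes E/v_{n-2},\qquad K=A\otimes E/v,$$
with $A=E$ if $n=1$. Then $\pi_0A$ is a discrete valuation ring with uniformizer $v$, and $K$ is a sum of even shifts of $K(n)$. We write $A_*M=\pi_*(A\otimes M)$, and similarly for $K$.

A perfect $E$-module $M$ has a $v$-Bockstein spectral sequence $(B^r(M),d_r)$, with $B^1(M)=K_*M$. A free cyclic summand of $A_*M$ contributes one class to every page. A cyclic summand of length $j$ contributes two classes to the pages $r\leq j$, joined by $d_j$. In particular, every $d_r$-boundary is the reduction of a torsion element of $A_*M$.

Some care is needed with products, as $K$ is not commutative when $p=2$. Let $\epsilon\in\kappa$, with $\epsilon=0$ if $p$ is odd. Let $\mcl V_\epsilon$ be the category of finite-dimensional $\ZZ/2$-graded $\kappa$-vector spaces with an odd differential $d$. We give it the usual tensor product and the symmetry
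$$a\otimes b\mapsto(-1)^{|a||b|}\,b\otimes a+\epsilon\,db\otimes da.$$
This is the ordinary symmetry whenever $a$ or $b$ is a cycle.

\begin{lem}\label{pages}
For each $r\geq1$, $B^r$ is a symmetric monoidal functor from the homotopy category of perfect $E$-modules to some $\mcl V_\epsilon$.
\end{lem}

\begin{proof}
We follow \cite[\S3]{strickland}. For a non-zero-divisor $x$, the module $E/x$ admits an associative unital product. Let $\partial$ be its connecting map. The module $E/x\otimes E/x$ has an even bottom cell, two odd cells, and an even top cell. So if $\pi_*N$ is even and killed by $x$, then:
\begin{enumerate}
\item[(a)] two maps $E/x\otimes E/x\to N$ agreeing on the bottom cell differ by a multiple of $\partial\otimes\partial$;
\item[(b)] two maps $E/x\otimes E/x\to\Sigma N$ agreeing on both copies of $E/x$ are equal.
\end{enumerate}

Choose the products on the $E/v_i$ by base change from the completed Johnson--Wilson spectrum $E^{h(\kappa^\times\rtimes\on{Gal}(\kappa/\FF_p))}$, whose coefficient ring modulo $(v_0,\dots,v_{n-1})$ is $\FF_p[v_n^{\pm1}]$. These make $A$ and $K$ into associative ring spectra, and give a K\"unneth isomorphism for $K_*$. By (a), the product on $E/v_i$ differs from its opposite by $c_i\,\partial\otimes\partial$, where $c_i$ comes from a Johnson--Wilson coefficient of degree $4p^i-2$. This degree is a multiple of $2(p^n-1)$ only if $p=2$ and $i=n-1$. In all other cases $c_i$ acts by zero on $K$-homology. Hence the symmetry on $B^1$ has the stated form.

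A class $a\in K_*M$ survives to $B^r$ if and only if it lifts to some $\tilde a\in(A/v^r)_*M$. Then $d_ra$ is represented by the reduction $a'$ of $\partial\tilde a$. Let $b$ be another such class. By (a), with $x=v^r$ and $N=E/v$, the product $\tilde a\tilde b$ reduces to $ab$ plus a multiple of $a'b'$. The latter term lifts to $A$-homology, so it is a permanent cycle. By (b), $\partial(\tilde a\tilde b)$ reduces to $a'b\pm ab'$. So $d_r$ satisfies the Leibniz rule. By induction, every page inherits a K\"unneth isomorphism. For $r\geq2$ all classes are $d_1$-cycles, so we may take $\epsilon=0$.
\end{proof}

For $1\leq r\leq\infty$, let $\beta_r(M)=\dim B^r(M)$. Let $\chi(M)$ be the even dimension minus the odd dimension of any page. These functions are additive on direct sums and multiplicative on tensor products. For a finite complex $Y$, let $b_h(Y)=\dim_{K(h)^*}K(h)^*(Y)$, where $K(0)=H\QQ$. Let $K_0(\on{DM}_\CC)$ be the Grothendieck ring of Deligne--Mumford stacks of finite type, defined by the scissor relations.

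\begin{prop}\label{measures}
Let $\mu$ be $\chi$ or one of the $\beta_r$. There is a ring homomorphism $\mu:K_0(\on{DM}_\CC)\to\ZZ$ with $\mu(\mcl X)=\mu(E^{\mcl X})$ for $\mcl X$ smooth and proper. It sends $\LL$ to $1$. On smooth projective varieties, $\chi$ is the Euler characteristic, $\beta_1=b_n$, and $\beta_\infty=b_{n-1}$.
\end{prop}

\begin{proof}
The homotopy type of $\mcl X$ is a finite homotopy colimit of classifying spaces of finite groups. These have finitely generated $E$-cohomology \cite{GS}, so the cochain spectrum $E^{\mcl X}$ is perfect, and $E^{\mcl X\times\mcl Y}=E^{\mcl X}\otimes E^{\mcl Y}$.

By Bergh's extension \cite[Theorem 1.1]{bergh} of Bittner's theorem \cite{bittner}, the group $K_0(\on{DM}_\CC)$ is presented by smooth proper stacks, with relations $[\emptyset]=0$ and
$$[\widetilde{\mcl X}]-[\mcl D]=[\mcl X]-[\mcl Z].$$
Here $\widetilde{\mcl X}\to\mcl X$ is the blow-up along a smooth center $\mcl Z$, or a root stack along a smooth divisor $\mcl Z$, and $j:\mcl D\hookrightarrow\widetilde{\mcl X}$ is the reduced preimage of $\mcl Z$.

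The fibers of $g:\mcl D\to\mcl Z$ are projective spaces or copies of $B\mu_e$. In either case their $E$-cohomology is free on some initial powers $1,z,z^2,\dots$ of the Euler class $z$ of the normal bundle of $\mcl D$. By Leray--Hirsch, $E^{\mcl D}$ is free over $E^{\mcl Z}$ on the same powers, over each component of $\mcl Z$. Tubular neighborhoods show that the four stacks form a homotopy pushout square, so we have a fiber sequence
$$E^{\mcl X}\to E^{\widetilde{\mcl X}}\oplus E^{\mcl Z}\to E^{\mcl D}.$$
The second map has a section. The summand indexed by $1$ lifts to $E^{\mcl Z}$. For $i\geq1$, the summand indexed by $z^i$ lifts via $j_*(z^{i-1}g^*(-))$, because $j^*j_*$ is multiplication by $z$. So the relations are respected.

Only the identity $\beta_\infty=b_{n-1}$ needs further comment. The number $\beta_\infty(Y)$ is the dimension of the $A[v^{-1}]$-cohomology of $Y$. Now $A[v^{-1}]$ is a field spectrum of height $n-1$, hence a sum of shifts of $K(n-1)$ \cite[Proposition 1.8]{HS}. So the attaching map of a cell vanishes in one theory if and only if it vanishes in the other. The dimensions therefore agree, by induction on the number of cells.
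\end{proof}

We also write $b_h$ for the resulting homomorphisms $K_0(\Var_\CC)\to\ZZ$.

\begin{lem}\label{gerbe}
Let a finite abelian group $\Gamma$ act on a quasi-projective complex variety $V$, with all stabilizers equal to $\Gamma'$. Then $V/\Gamma$ has a stratification such that the restriction of $V\sq\Gamma$ to each stratum $U$ is $U\times B\Gamma'$.
\end{lem}

\begin{proof}
The map $V\sq\Gamma\to V/\Gamma$ is a $\Gamma'$-gerbe. Over a generic point, the $\Gamma/\Gamma'$-torsor $V$ lifts to a $\Gamma$-torsor by Kummer theory. So the gerbe is trivial on a non-empty open set, and we conclude by Noetherian induction.
\end{proof}

We use the power structure of \cite{GLM}. If $T_1,T_2,\dots$ are finite sets, the coefficient of $t^m$ in $(1+\sum|T_i|t^i)^{[U]}$ is
\begin{equation}\label{power}
\sum_{\sum im_i=m}\Big[\Big(\on{Conf}_{\sum m_i}(U)\times\prod_iT_i^{m_i}\Big)\Big/\prod_iS_{m_i}\Big],
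\end{equation}
where $\on{Conf}$ is the ordered configuration space. The operation $f\mapsto f^{[U]}$ is multiplicative in $f$, turns sums in $[U]$ into products, commutes with $t\mapsto t^j$, and sends $(1-t)^{-1}$ to $Z_U(t)$.

\begin{lem}\label{wreath}
For each finite abelian group $\Gamma$ there is a series $f_\Gamma\in1+t\ZZ[[t]]$ such that, for all $\mu$ as above and all quasi-projective $U$,
$$\sum_{m\geq0}\mu\big((U\times B\Gamma)^m\sq S_m\big)t^m=\mu\big(f_\Gamma(t)^{[U]}\big).$$
If $\Gamma$ is trivial, the linear coefficient of $f_\Gamma$ is $1$.
\end{lem}

\begin{proof}
Put $\Gamma_i=\Gamma\wr S_i$. Its Sylow subgroups are built from abelian groups by products and wreath products with cyclic groups of prime order. So $K(n)^*(B\Gamma_i)$ is even \cite[Theorem E and \S7]{HKR}, and the perfect module $E^{B\Gamma_i}$ is free on even generators. Choose a finite set $T_i$ and an equivalence of $E$-modules $E^{B\Gamma_i}\simeq E^{T_i}$. Let $f_\Gamma=1+\sum|T_i|t^i$.

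Stratify $(U\times B\Gamma)^m\sq S_m$ by the numbers $m_i$ of points of multiplicity $i$. The strata are $V\sq\prod_i(\Gamma_i\wr S_{m_i})$, where $V=\on{Conf}_{\sum m_i}(U)$ and the group acts through $\Sigma=\prod_iS_{m_i}$. We claim that for any quasi-projective $\Sigma$-variety $V$,
$$\mu\Big(V\sq\prod_i(\Gamma_i\wr S_{m_i})\Big)=\mu\Big(\Big(V\times\prod_iT_i^{m_i}\Big)\sq\Sigma\Big).$$
By additivity we may assume $V$ is smooth and projective. The cochains on the left are then
$$\Big(E^V\otimes\bigotimes_i(E^{B\Gamma_i})^{\otimes m_i}\Big)^{h\Sigma}.$$
Replacing $E^{B\Gamma_i}$ by $E^{T_i}$ gives the cochains on the right, which proves the claim. As $\Sigma$ acts freely on the configuration space, the lemma follows from \eqref{power}.
\end{proof}

The coefficients of $\zeta(t)$ are virtual combinations of smooth projective varieties, so torsion might cancel in them. To avoid this, we compare them with actual smooth proper stacks.

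Let $X$ be a smooth projective $G$-variety, and fix a surjection $\pi=\ZZ^d\to G$. For $\Lambda\subset\pi$ of finite index, and $m\geq0$, put
$$\mcl Y_\Lambda=X^\Lambda\sq(\pi/\Lambda),\qquad
\mcl M_m=\coprod_{\sum i_\Lambda[\pi:\Lambda]=m}\ \prod_\Lambda\mcl Y_\Lambda^{\,i_\Lambda}\sq S_{i_\Lambda}.$$
There are finitely many subgroups of each index, so $\mcl M_m$ is smooth and proper.

\begin{prop}\label{product}
There are integers $c_1=1,c_2,c_3,\dots$ such that, for all $\mu$ as above,
$$\sum_{m\geq0}\mu(\mcl M_m)t^m=\prod_{j\geq1}\mu\big(\zeta(t^j)\big)^{c_j}.$$
Hence two such measures agree on all the $\mcl M_m$ if and only if they agree on all the coefficients of $\zeta$.
\end{prop}

\begin{proof}
Let $\pi_H\subset\pi$ be the preimage of $H$. By Lemma \ref{gerbe}, $\mcl Y_\Lambda$ is piecewise isomorphic to the disjoint union of the stacks $U_H\times B(\pi_H/\Lambda)$, over those $H$ with $\pi_H\supset\Lambda$. The series $\sum_i[\mcl Y^i\sq S_i]t^i$ is multiplicative over a stratification of $\mcl Y$. So by Lemma \ref{wreath}, the left side is the image under $\mu$ of
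$$\prod_H\prod_{\Lambda\subset\pi_H}f_{\pi_H/\Lambda}\big(t^{[G:H][\pi_H:\Lambda]}\big)^{[U_H]}.$$
Every $\pi_H$ is isomorphic to $\ZZ^d$. So this equals $\prod_Hf(t^{[G:H]})^{[U_H]}$ for the single series
$$f(t)=\prod_{\Lambda\subset\ZZ^d}f_{\ZZ^d/\Lambda}\big(t^{[\ZZ^d:\Lambda]}\big)=1+t+\cdots.$$
Writing $f(t)=\prod_j(1-t^j)^{-c_j}$ gives the formula. The last assertion follows by induction on the degree, since $c_1=1$.
\end{proof}

\section{Torsion in Symmetric Powers}

We keep the notation of the last section. Let $M=\bigoplus_{w\geq1}M_w$ be an $E$-module graded by \emph{weight}, with each $M_w$ perfect. Let
$$\Free(M)=\bigoplus_{i\geq0}(M^{\otimes i})_{hS_i}$$
be the free commutative algebra on $M$, localized at $K(n)$ in each weight. We assume that each weight of $\Free(M)$ is perfect; this will be evident in our application. The goal of this section is to show that, under a parity hypothesis, any torsion in $A_*\Free(M)$ must be unbounded.

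\begin{prop}\label{unbounded}
Suppose $B^\infty(\Free(M))$ is even, and a single power of $v$ kills the torsion of $A_*\Free(M)$ in all weights. Then $K_*\Free(M)$ is even.
\end{prop}

We need two lemmas.

\begin{lem}\label{nilpotent}
Let $R$ be a $K(n)$-local commutative $E$-algebra, and let $x\in A_*R$ be a homogeneous element killed by a power of $v$. Then its reduction $\bar x\in K_*R$ is nilpotent.
\end{lem}

\begin{proof}
Burklund, Schlank and Yuan \cite[Theorem 5.1]{BSY} show that every $T(n)$-local $\mathbb{E}_\infty$-ring, and so in particular $R$, has a nilpotence-detecting map to the Lubin--Tate theory $R'$ of a perfect $\FF_p$-algebra. This means that a map of compact $T(n)$-local $R$-modules is $\otimes$-nilpotent if it becomes so over $R'$.

The sequence $v_0,\dots,v_{n-1}$ is regular in $\pi_*R'$, so $A_*R'$ has no $v$-torsion. Thus $x$, and hence $\bar x$, vanishes over $R'$. The $R$-module $K\otimes R$ is $T(n)$-locally compact, since it is a finite $R$-module and a retract of its smash product with a type $n$ complex. So multiplication by $\bar x$ on this module is $\otimes$-nilpotent. Evaluating a vanishing tensor power on $1\otimes\cdots\otimes1$ and multiplying out shows that $\bar x$ is nilpotent.
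\end{proof}

\begin{lem}\label{hopf}
Let $\mcl H=\bigoplus_{w\geq0}\mcl H_w$ be a weight-graded commutative and cocommutative bialgebra in $\mcl V_\epsilon$, with $\mcl H_0=\kappa$, and let $\mcl H^\vee$ be its graded dual. Suppose that all homogeneous boundaries in $\mcl H$ and in $\mcl H^\vee$ are nilpotent, and that the homology of $\mcl H$ is even. Then $\mcl H$ is even.
\end{lem}

\begin{proof}
Suppose not, and let $w$ be the least weight containing a non-zero odd element. The homology of $\mcl H_w$ is even, so $d$ is non-zero on the odd part of $\mcl H_w$ or on the odd part of $\mcl H_w^\vee$. The hypotheses are self-dual. So we may assume there is an odd $y\in\mcl H_w$ with $x=dy\neq0$.

All lower weights are even, so $y$ is primitive, and hence so is $x$. As $x$ is an even cycle, it is central and each $x^{p^i}$ is primitive. Since $x$ is nilpotent, there is a largest power $q$ of $p$ (possibly $q=1$) with $x^q\neq0$. Put
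$$\xi=x^q,\qquad\eta=x^{q-1}y,$$
so that $d\eta=\xi$ and $\xi^p=0$.

For $a\in\mcl H$, let $\partial_a$ be the operator on $\mcl H^\vee$ transpose to left multiplication by $a$. Then $\partial_x$ and $D=\partial_\xi$ are derivations commuting with $d$, and $D^p=0$. Choose an even $f\in\mcl H^\vee_{qw}$ with $f(\xi)=1$, and put $e=df$. Then
$$Df=1,\qquad De=0,\qquad e(\eta)=\pm1.$$

Suppose $p$ is odd. Then $e^2=0$, so $f^{p-1}e$ is an odd cycle, and therefore equals $dz$ for some $z$. Applying $D^{p-1}$ gives $-e=d(D^{p-1}z)$. Evaluating at $\eta$ gives $\pm1=z(\xi^p)=0$, a contradiction.

Suppose $p=2$, and put $T=\partial_\eta=\partial_x^{q-1}\partial_y$. Then $DT=TD$ and $dT+Td=D$. The operator $\partial_y$ obeys the Leibniz rule on products of cycles, because the $\epsilon$-term in the symmetry pairs to zero with them. Also $e$ is central, so $\partial_x(e^2)=0$. Hence for odd $j$,
$$T(e^j)=\partial_x^{q-1}(e^{j-1}\partial_ye)=e^{j-1}Te=e^{j-1}.$$
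Since $e$ is nilpotent, there is a least $j$ such that $e^j=dc$ for some $c$ with $Dc=0$. We have $j>0$, and we may take $c$ to have the parity of $j+1$.

If $j$ is odd, then
$$e^{j-1}=Tdc=dTc+Dc=d(Tc),$$
and $D(Tc)=0$. If $j$ is even, then $fe^{j-1}+c$ is an odd cycle, so it equals $dz$ for some $z$. Applying $D$ gives $e^{j-1}=d(Dz)$, and $D(Dz)=0$. Either case contradicts the minimality of $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unbounded}]
The diagonal $M\to M\oplus M$ makes $\Free(M)$ a commutative and cocommutative bialgebra. The components of the coproduct are the transfers for $S_i\times S_j\subset S_{i+j}$. In $K(n)$-local spectra, the norm map from homotopy orbits to homotopy fixed points of a finite group is an equivalence \cite{GSa,HSa}. Hence
$$\Free(M)^\vee=\bigoplus_i\big((M^\vee)^{\otimes i}\big)^{hS_i}\simeq\Free(M^\vee).$$
This identification respects products, because norm maps carry projections of homotopy orbits to transfers of homotopy fixed points.

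Suppose the Bockstein spectral sequence of $\Free(M)$ has a non-zero differential. By hypothesis there is a last one, say $d_r$. By Lemma \ref{pages}, $\mcl H=B^r(\Free(M))$ is a commutative and cocommutative bialgebra in some $\mcl V_\epsilon$, with dual algebra $B^r(\Free(M^\vee))$. Its homology is $B^\infty(\Free(M))$, which is even.

Boundaries in $\mcl H$ and $\mcl H^\vee$ are reductions of torsion classes. They are nilpotent by Lemma \ref{nilpotent}, applied to the $K(n)$-localizations of the two free algebras. (Localization does not change $K$-homology.) So $\mcl H$ is even by Lemma \ref{hopf}, contradicting $d_r\neq0$. Thus $B^1=B^\infty$ is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Fix $p$. We show by induction on $n\geq0$ that
\begin{equation}\label{induction}
b_n(\zeta(t))=\chi(\zeta(t)).
\end{equation}

Each $[U_H]$ is an integral combination of the classes $[X^{H'}/G]$. So the coefficients of $\zeta$ are polynomials in the classes $[\Sym^j(X^{H'}/G)]$. These varieties are finite quotients of smooth projective varieties with no odd rational cohomology. Their rational cohomology is therefore pure and even. For any variety $V$ we have
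$$b_0(V)=\sum_{i,w}(-1)^{i+w}\dim\on{gr}^W_wH^i_c(V,\QQ),$$
so \eqref{induction} holds for $n=0$.

Now let $n\geq1$, and work at height $n$. Let $M=\bigoplus_\Lambda E^{\mcl Y_\Lambda}$, with $E^{\mcl Y_\Lambda}$ in weight $[\pi:\Lambda]$. By the K\"unneth formula and the norm equivalence, the weight $m$ part of $\Free(M)$ is the perfect module $E^{\mcl M_m}$. We check the two hypotheses of Proposition \ref{unbounded}.

First, $\beta_\infty=b_{n-1}$ and $\chi$ agree on $\zeta$, by induction. By Proposition \ref{product}, they agree on every $\mcl M_m$. This says that $B^\infty(\Free(M))$ is even.

Second, by Corollary \ref{specialize}, the coefficients of $\zeta$ lie in a finitely generated subring of $K_0(\Var_\CC)/(\LL-1)$. Enlarging this subring, we may assume it is generated by finitely many smooth projective varieties. For some $r$, the ring homomorphisms $\beta_r$ and $\beta_\infty$ agree on these generators, hence on $\zeta$, hence on every $\mcl M_m$. So $v^{r-1}$ kills the torsion of $A_*\Free(M)$.

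We conclude that $K(n)^*(\mcl M_m)$ is even for all $m$. Thus $\beta_1$ and $\chi$ agree on the $\mcl M_m$, and Proposition \ref{product} gives \eqref{induction} at height $n$. This completes the induction.

Finally, $X^H\sq(G/H)=\mcl Y_{\pi_H}$ is open and closed in $\mcl M_{[G:H]}$. So its Morava $K$-theory is even at every height.
\end{proof}

\section{Conics and Quadrics}

It remains to find flag varieties that are not even. From now on $p=2$. Let $b:K_0(\Var_\CC)\to\ZZ$ be the ring homomorphism sending a smooth projective $Y$ to $\dim H^*(Y,\FF_2)$; it exists by \cite{bittner}. Put $\delta=b-\chi$. This is an additive function vanishing on $\ZZ[\LL]$ and on the ideal $(\LL-1)$. For smooth projective $Y$,
$$\delta(Y)=2\dim H^{\rm odd}(Y,\FF_2).$$

\begin{lem}\label{evenfacts}
Let $X$ be an even $G$-variety.
\begin{enumerate}
\item If $P$ is a $G$-stable union of components of some $X^H$, then $\delta(P/G)=0$.
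\item Suppose $G=G'\times G''$, and $P$ is a $G'$-stable union of components of $X^{G''}$. Then every smooth $G'$-equivariant retract of $P$ is an even $G'$-variety.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix $n$. For $H'\supset H$, the stack $P^{H'}\sq(G/H')$ is open and closed in $X^{H'}\sq(G/H')$, so $\beta_1$ and $\chi$ agree on it. By Lemma \ref{gerbe}, its class is
$$[P^{(H')}/G]+\sum_{H''\supsetneq H'}[P^{(H'')}/G]\,[B(H''/H')].$$
The two measures also agree on each $B(H''/H')$. By descending induction on $H'$, they agree on each $P^{(H')}/G$, and hence on $P/G$. So $b_n(P/G)=\chi(P/G)$ for all $n$. For large $n$, the Atiyah--Hirzebruch spectral sequence for $K(n)$ collapses on any given smooth projective variety, for degree reasons. So $b_n(P/G)=b(P/G)$ for large $n$.

(2) Let $P'$ be the retract and $H\subset G'$. Then $(P')^H\sq(G'/H)$ is a retract of an open and closed substack of $X^{H\times G''}\sq(G'/H)$.
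\end{proof}

Let $G_0=\{\pm1\}^4$, and regard monomials in $s_1,\dots,s_4$ as characters of $G_0$. Let $W_j=\CC^3$, equipped with the sum of squares $\varphi_j$, with $G_0$ acting diagonally through the three coefficients of $q_j$. Let $C_j\subset\PP(W_j)$ be the conic $\varphi_j=0$. Its twisted form is the conic $q_j=0$. For $J\subset\{1,2,3,4\}$ put $C_J=\prod_{j\in J}C_j$, and let $C=C_1\times C_2\times C_3\times C_4$.

\begin{prop}\label{fourconics}
We have $\delta(C/G_0)>0$. In particular, $C$ is not even.
\end{prop}

\begin{proof}
The group $G_0$ acts on $C_j\simeq\PP^1$ through a Klein four-group $G_0/N_j$. For $i\neq j$, the coefficients of $q_i$ and $q_j$ generate the character group of $G_0$, so $N_i\cap N_j=1$.

Let $g\neq1$ and $h\notin\langle g\rangle$. The three non-trivial elements of $\langle g,h\rangle$ lie in at most three of the four groups $N_j$. So $\langle g,h\rangle$ acts faithfully on some $C_j$, where $h$ exchanges the two fixed points of $g$. Thus every component of $C^g$ has setwise stabilizer exactly $\langle g\rangle$. In particular, the loci $C^g$, $g\neq1$, are pairwise disjoint.

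Blow up all these loci, and let $Y$ be the quotient of the blow-up by $G_0$. Each non-trivial stabilizer now acts by a reflection, so $Y$ is smooth and projective. The components of $C^g$ are points or copies of $\PP^1$. Each maps bijectively to its image in $C/G_0$, and is replaced in $Y$ by its projectivized normal bundle. So $[Y]-[C/G_0]\in\ZZ[\LL]$, and it suffices to show that $H^3(Y,\FF_2)\neq0$.

Consider the map
$$(\ZZ/2)^6\simeq H^2(G_0,\CC^\times)\to H^2(G_0,\CC(C)^\times)\subset\on{Br}(\CC(Y)).$$
Its kernel is a quotient of $H^1(G_0,\CC(C)^\times/\CC^\times)$. Since $\on{Div}(C)$ is a permutation module, this group is in turn a quotient of $\on{Pic}(C)^{G_0}=\ZZ^4$. So the map is non-zero.

Classes in the image are unramified wherever the action is free. At the remaining divisors of $Y$, the decomposition group is some $\langle g\rangle$. As $H^2(\langle g\rangle,\CC^\times)=0$, the classes vanish over the completions at these divisors. By purity, $\on{Br}(Y)$ has an element of order $2$. Since $Y$ is unirational, $H^2(Y,\mcl O_Y)=0$, so $\on{Br}(Y)$ is the torsion subgroup of $H^3(Y,\ZZ)$. Hence $H^3(Y,\FF_2)\neq0$.
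\end{proof}

We now place the four conics inside a single quadric. Let $W=W_1\oplus\cdots\oplus W_4$, and let $Q\subset\PP(W)$ be defined by $\sum_j\varphi_j(x_j)=0$. Let $S=\{\pm1\}^4$ act by signs on the four summands, and put $G_1=G_0\times S$. Then $Q^\tau$ is the quadric of Theorem \ref{main}(2), over $k_8$.

\begin{prop}\label{quadric}
The $G_1$-variety $Q$ is not even.
\end{prop}

\begin{proof}
Suppose it is. For non-empty $J\subset\{1,2,3,4\}$, let $Q_J=Q\cap\PP(\bigoplus_{j\in J}W_j)$. This is a component of the fixed locus of an element of $S$, so $\delta(Q_J/G_1)=0$ by Lemma \ref{evenfacts}(1). In particular, $\delta(C_j/G_0)=0$ for each $j$. Let $Q_J^\circ\subset Q_J$ be the locus where $x_j\neq0$ for all $j\in J$. By inclusion-exclusion, $\delta(Q_J^\circ/G_1)=0$.

We compute this class modulo $\LL-1$ when $|J|\geq2$. Recall that a variety with a $\mathbb{G}_m$-action is congruent to its fixed locus modulo $\LL-1$. The same then holds after dividing both by a commuting finite group.

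Stratify $Q_J^\circ$ according to which of the $\varphi_j(x_j)$, $j\in J$, vanish. If $\varphi_j(x_j)=0$, then scaling $x_j$ is a $\mathbb{G}_m$-action on the stratum with no fixed points. So these strata contribute nothing. On the remaining stratum, the map
$$x\mapsto\big(([x_j])_{j\in J},\ [\varphi_j(x_j)]_{j\in J}\big)$$
induces a bijective morphism from the quotient by $S$ to
$$\prod_{j\in J}(\PP(W_j)\setminus C_j)\times\Pi,\qquad
\Pi=\Big\{[z]\in\PP^{|J|-1}:\sum z_j=0,\ \prod z_j\neq0\Big\}.$$
The group $G_0$ acts trivially on $\Pi$. As $\Pi$ is the complement of $|J|$ general hyperplanes in $\PP^{|J|-2}$, we have $[\Pi]\equiv(-1)^{|J|}$.

Now expand the product. Using a diagonal $\mathbb{G}_m$-action, we may replace each factor $\PP(W_j)$ by its three coordinate points, which are fixed by $G_0$. We obtain
$$0=\delta(Q_J^\circ/G_1)=\sum_{I\subset J}(-3)^{|J\setminus I|}\,\delta(C_I/G_0).$$
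By induction on $|J|$, we get $\delta(C_J/G_0)=0$ for all $J$. This contradicts Proposition \ref{fourconics}.
\end{proof}

\begin{cor}\label{flags}
Let $X$ be the variety of isotropic flags of dimensions $1\leq m_1<\cdots<m_l\leq N/2$ for the sum of squares on $\CC^N$. Suppose $N\geq16$, or $N\geq12$ and $m_l=1$. Then $X$ is not even for some group $\{\pm1\}^d$ acting diagonally on $\CC^N$.
\end{cor}

\begin{proof}
First suppose $m_l\leq3$, so that $2(m_l-1)\leq N-12$. Write $\CC^N=W\oplus V$. Let $G_1$ act on $W$, and let another factor $\{\pm1\}$ act by sign on $V$. Among the flags fixed by this factor, consider those whose members all meet $W$ in a line. They form an open and closed subvariety $Q\times P$, where $P$ is a non-empty variety of isotropic flags in $V$. As $G_1$ acts trivially on $P$, this retracts equivariantly onto $Q$. Now apply Lemma \ref{evenfacts}(2) and Proposition \ref{quadric}.

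Next suppose $m_l\geq4$. Add one coordinate to $W_j$ to obtain the sum $W_j'$ of all four characters of $G_0/N_j$. Then $G_0$ acts through $\on{SO}(W_j')$. Write $\CC^N=W_1'\oplus\cdots\oplus W_4'\oplus V$. Let $S$ act by signs on the $W_j'$, and let $G_0\times S$ act trivially on $V$.

Since $4\leq m_l\leq N/2$, there is an $S$-stable isotropic subspace of dimension $m_l$ meeting every $W_j'$ non-trivially. Choose an $S$-fixed flag with this as its largest member. The component of $X^S$ through it is $P_1\times\cdots\times P_4\times P$. Here $P_j$ is a component of a variety of non-trivial isotropic flags in $W_j'$, and $G_0$ acts trivially on $P$.

Intersection with $W_j$ identifies each of the two families of isotropic planes in $W_j'$ with $C_j$. Moreover, an isotropic line lies in exactly one plane of each family. So $P_j$ is equivariantly isomorphic to $C_j$ or to $C_j\times C_j$. Our component therefore retracts onto $C$, and we conclude by Lemma \ref{evenfacts}(2) and Proposition \ref{fourconics}.
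\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose the classes $[\Sym^mX]$ lie in a finitely generated subring. This is expressed by countably many identities, each involving finitely many varieties. So we may replace $F$ by a countable subfield, and then embed it in $\CC$. The supposition is preserved by any extension of $k$.

In cases (1) and (2), extending scalars to $k_4$ or $k_8$ turns $X$ into $C^\tau$ or $Q^\tau$. In cases (3) and (4), take the action given by Corollary \ref{flags}. Write its diagonal characters as monomials $\lambda_1,\dots,\lambda_N$ in $s_1,\dots,s_d$, and choose $\gamma_1,\dots,\gamma_N\in\CC$ algebraically independent over $F$. Then $a_i\mapsto\gamma_i\lambda_i$ embeds $k$ in $k_d$, and the generic form becomes isomorphic to $\langle\lambda_1,\dots,\lambda_N\rangle$. So in every case, $X$ becomes the twisted form of a complex flag variety $X_0$ which is not even.

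It remains to check the cohomological hypothesis of Theorem \ref{criterion}. Let a finite group $H$ act on $X_0$, and let $x\in X_0^H$. The map $H^0(X_0,T_{X_0})\to T_xX_0$ is surjective, and remains so on $H$-invariants. So the identity component of the centralizer of $H$ in the linear algebraic group $\on{Aut}(X_0)$ acts transitively on each component of $X_0^H$. These components are therefore flag varieties, and have no odd cohomology. Theorem \ref{criterion} now says that $X_0$ is even, a contradiction.
\end{proof}

\begin{rem}
The phenomenon is not confined to orthogonal groups. The quadric $Q$ is the fixed locus of the involution $(\ell,h)\mapsto(h^\perp,\ell^\perp)$ on the variety of incident lines and hyperplanes in $W$. It is also the fixed locus of the Klein four-group in $\on{PGL}_2$, acting on the variety of isotropic planes in the symplectic space $\CC^2\otimes W$. Both actions commute with $G_1$. By Lemma \ref{evenfacts}(2) and Theorem \ref{criterion}, we obtain twisted flag varieties of unitary and of symplectic type with irrational zeta function.
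\end{rem}

\begin{rem}
Our measures all send $\LL$ to $1$, so they say nothing once $\LL-1$ is inverted. We also do not know the least dimension of a quadric with irrational zeta function. Finally, the question for Severi--Brauer varieties is not settled here. Theorem \ref{criterion} applies to them, but we have no example of a finite abelian group action on $\PP^N$ which fails to be even.
\end{rem}

\end{document}
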